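\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.7cm]{geometry}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\weakto}{\rightharpoonup}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GL}{\mathrm{GL}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Extremal functions for Knapp--Stein operators\\
on real flag manifolds of arbitrary rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every real flag manifold $G/P$ the Knapp--Stein intertwining operators satisfy a $G$-invariant inequality of Hardy--Littlewood--Sobolev type,
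$$
\Big|\iint \frac{f(x)f'(y)}{|x\cdot y|^{\lambda}}\,dx\,dy\Big|\le C\|f\|_p\|f'\|_p,\qquad 1<p<2 .
$$
We prove that the best constant is always attained and that maximizing sequences are compact modulo the symmetry group. This extends the conformally invariant case of Lieb's existence theorem from the sphere to all semisimple groups and all parabolic subgroups. The whole range of exponents is covered, including those for which the kernel is a singular distribution, as well as operators on homogeneous Hermitian vector bundles. The main step is an inverse theorem, proved by means of semialgebraic geometry and real geometric invariant theory.
\end{abstract}

\section*{Introduction}
\setcounter{section}{1}

Let $G$ be a noncompact semisimple Lie group and let $P$ be a parabolic subgroup. The flag manifold $G/P$ can be realized as a family of lines in a Euclidean space. Denoting by $X$ the set of unit vectors on these lines, we consider the inequality
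\begin{equation}\label{eq:HLS}
\Big|\int_X\!\int_X \frac{f(x)f'(y)}{|x\cdot y|^{\lambda}}\,dx\,dy\Big|\le C\|f\|_p\|f'\|_p,
\qquad 0<\lambda<\frac m2,\quad \frac1p=1-\frac\lambda m,
\end{equation}
where $m>0$ is determined by the realization. In general the kernel is integrable only for small $\lambda$, and for the other values it is defined by analytic continuation. The resulting operator is the standard intertwining operator of Knapp and Stein \cite{KS}. Its boundedness follows from a classical interpolation argument (cf.\ \cite{Stein56,Stein67}). We ask whether the best constant in \eqref{eq:HLS} is attained. Both sides are invariant under the noncompact group $G$, so the direct method does not apply.

If $G/P$ is a sphere with its conformal group, then \eqref{eq:HLS} is the conformally invariant Hardy--Littlewood--Sobolev inequality; see \O rsted \cite{Orsted} for this point of view. Lieb \cite{Lieb} proved that extremal functions exist and found them, and Lions \cite{Lions} obtained the existence by concentration-compactness. The other groups of real rank one were studied by Frank and Lieb \cite{FrankLieb} and by Christ, Liu and Zhang \cite{CLZ}. For related conformally invariant inequalities for vector fields and differential forms we refer to Frank and Loss \cite{FrankLoss} and to the recent work of Wang and Zhang \cite{WangZhang}.

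In higher rank the results that we know of concern particular manifolds. On Grassmannians the operators in \eqref{eq:HLS} are the cosine transforms of convex geometry \cite{OP}. On the projective space one of them is the Radon transform, whose extremal functions were obtained by Christ \cite{Christ2,Christ3} and Drouot \cite{Drouot}. On the Lorentzian quadric the family is tied to the Strichartz inequality for the wave equation, for which Ramos \cite{Ramos} proved the existence of maximizers with the help of bilinear restriction estimates. To our knowledge the question has remained open for a general flag manifold. We answer it affirmatively by one argument which uses no classification.

There are three obstacles. First, no rearrangement inequality is available on a general $G/P$, and the kernel need not be positive or even a measure. Second, in higher rank the kernel $x\mapsto|x\cdot y|^{-\lambda}$ is singular along a variety of positive dimension. A maximizing sequence might therefore concentrate on thin curved sets of many shapes, and one has to prove that only the shapes produced by $G$ matter. For a Radon-like transform this is the content of Christ's theory of quasiextremals \cite{Christ1}. Third, a maximizing sequence is not known to converge almost everywhere, in particular if it is confined to an invariant subspace, so the Brezis--Lieb lemma cannot be used directly.

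We proceed as follows. As in Lutwak's dual Brunn--Minkowski theory \cite{Lutwak}, a function on $X$ is represented by a star-shaped subset of the cone over $X$. If two such sets interact strongly, then a dependent random choice (cf.\ \cite{FS}) puts a fixed part of them into a pair of polar ellipsoids. We prove that these ellipsoids are comparable to $G$-images of a ball. To this end we recover the quadratic equations of the cone from finitely many derivatives of the kernel at a single point. A good point is supplied by the Yomdin--Gromov lemma, and the real Kempf--Ness theorem completes the argument. Minimal vectors were used earlier, for affine invariant measures, by Gressman \cite{Gressman}.

This inverse theorem leads to a splitting of the form along any bounded sequence. Following Lions \cite{Lions} and Solimini \cite{Solimini} we extract possibly infinitely many profiles. As in Mederski's treatment of the curl-curl equation \cite[Section 5]{Mederski}, their total mass is controlled by lower semicontinuity on disjoint balls. We prove the splitting for small $\lambda$ only and reach the singular kernels by analytic continuation.

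Section 2 contains the hypotheses and the statements. In Section 3 we collect properties of the cone and of the operators. The inverse theorem is proved in Section 4, the splitting in Section 5, and the existence theorem in Section 6.

\section{Main results}

Let $G$ be a connected noncompact semisimple Lie group with finite centre. It acts linearly, with finite kernel, on a real vector space $V$ of dimension $d$, and we use the same letter for an element of $G$ and its image in $\mathrm{SL}(V)$. We fix an inner product $\xi\cdot\eta$ for which a Cartan involution of $G$ is given by $g\mapsto g^{-T}$, and we extend the inner product bilinearly to $V_\C$. Let $K$ be the corresponding maximal compact subgroup. Our first assumption is the following.
\begin{itemize}
\item[(G1)] $V_\C$ is irreducible and has a highest weight vector $\xi_0\in V$, $|\xi_0|=1$.
\end{itemize}
Let $\Xi_\C=G_\C\,\xi_0$ be the cone of all highest weight vectors, and put
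$$
\Xi=\Xi_\C\cap V,\qquad X=\{\xi\in\Xi:\ |\xi|=1\},\qquad B_R=\{\xi\in\Xi:\ |\xi|<R\}.
$$
The stabilizer $P=MAN$ of the line $\R\xi_0$ is a parabolic subgroup, and $\Xi/\R^*=G/P$. Let $dx$ be the probability measure on $X$ which is invariant under $K$ and under $x\mapsto-x$.
\begin{itemize}
\item[(G2)] For some $m>0$ the measure $d\omega(tx)=m\,t^{m-1}dt\,dx$ on $\Xi$ is $G$-invariant.
\end{itemize}
Finally, let $\Pi$ be the orthogonal projection of $V\otimes V$ onto $V_2=\operatorname{span}\{\xi\otimes\xi:\xi\in\Xi\}$, and let $\Gamma$ be the group of all $\gamma\in\GL(V)$ such that $\gamma\otimes\gamma$ commutes with $\Pi$.
\begin{itemize}
\item[(G3)] The identity component of $\Gamma$ consists of the maps $tg$ with $t>0$, $g\in G$.
\end{itemize}

\emph{Every real flag manifold arises in this way.} Indeed, given $G$ and $P$, discard the simple factors which act trivially on $G/P$, and let $V$ be spanned by the orbit of the line $\Lambda^{\dim\mathfrak n}\mathfrak n\subset\Lambda^{\dim\mathfrak n}\mathfrak g$. Then (G1) and (G2) hold with $m=1$. Condition (G3) is a normalization which says that $G$ is the full connected symmetry group of the cone. By Lemma \ref{LemFull} it can always be achieved by enlarging $G$, and this changes neither $X$ nor the inequality \eqref{eq:HLS}. By a theorem of Demazure \cite{Demazure}, which we shall not use, an enlargement is needed only if $G_\C/P_\C$ has a factor which is a projective space of $\mathrm{Sp}_{2k}$, a spinor variety of $\mathrm{SO}_{2k+1}$ or the quadric of $G_2$.

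If $P$ is maximal, then (G2) follows from (G1), and smaller representations can be used. For example, $G=\mathrm{SO}_0(n+1,1)$ and $V=\R^{n+2}$ give the sphere, with $m=n$, and $G=\mathrm{SL}(n,\R)$ and $V=\Lambda^k\R^n$ give a Grassmannian, again with $m=n$. We stress that in what follows $P$ need not be maximal, $N$ need not be abelian, and $P$ need not be conjugate to the opposite subgroup $\bar P=MA\bar N$.

We also allow vector-valued functions. Let $\chi$ be an irreducible unitary representation of $MA$ on a finite-dimensional space $E$, and consider the Hermitian bundles
$$
\cE=G\times_PE,\qquad \cE'=G\times_{\bar P}E^* .
$$
We identify $gP$ with $\R g\xi_0$ and $g\bar P$ with $\R g^{-T}\xi_0$, and we pull both bundles back to $\Xi$. All sections are assumed to be even in $\xi$. The group $G$ acts on them, and
$$
|gf|(\xi)=|f|(g^{-1}\xi),\qquad |gf'|(\eta)=|f'|(g^{T}\eta)
$$
for sections $f$ of $\cE$ and $f'$ of $\cE'$. If $\xi,\eta\in\Xi$ and $\xi\cdot\eta\ne0$, then $\R\xi=\R g\xi_0$ and $\R\eta=\R g^{-T}\xi_0$ for some $g\in G$, unique modulo $MA$. Hence $\langle[g,e],[g,e']\rangle=e'(e)$ is a $G$-invariant bilinear pairing of norm one between $\cE_\xi$ and $\cE'_\eta$. For trivial $\chi$ it is the product of two numbers, and a reader interested in \eqref{eq:HLS} may keep to this case.

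For smooth sections over $X$ and $\Re z\le0$ we set
\begin{equation}\label{eq:Iz}
I_z(f,f')=\int_X\!\int_X\frac{\langle f(x),f'(y)\rangle}{|x\cdot y|^{z}}\,dx\,dy .
\end{equation}
This family of forms extends meromorphically to $\C$. From now on we fix
$$
0<\lambda<\frac m2,\qquad \frac1p=1-\frac\lambda m ,
$$
so that $p$ is an arbitrary number in $(1,2)$. We denote by $T$ the first nonzero coefficient in the Laurent expansion of $I_z$ at $z=\lambda$. Thus $T=I_\lambda$ except for finitely many $\lambda$. Let $L^p(\cE)$ and $L^p(\cE')$ be the spaces of $L^p$ sections over $X$. Their elements are extended to $\Xi$ as homogeneous sections of degree $-m/p$. Then $G$ acts isometrically on both spaces, and we shall see that $T$ is a bounded invariant form on $L^p(\cE)\times L^p(\cE')$.

\begin{Th}\label{ThMain}
Suppose that (G1)--(G3) hold. Then the norm of $T$ on $L^p(\cE)\times L^p(\cE')$ is attained. More generally, let $W\subset L^p(\cE)$ and $W'\subset L^p(\cE')$ be weakly closed $G$-invariant cones such that
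$$
S:=\sup\big\{|T(f,f')|:\ f\in W,\ f'\in W',\ \|f\|_p=\|f'\|_p=1\big\}>0 .
$$
Then for every maximizing sequence $(f_n,f_n')$ there are $g_n\in G$ such that a subsequence of $(g_n^{-1}f_n,g_n^{-1}f_n')$ converges in norm to a maximizer.
\end{Th}

In particular \eqref{eq:HLS} has extremal functions on every real flag manifold and for every $p\in(1,2)$. As $W$ and $W'$ one may take any closed subrepresentations or, in the scalar case, the real or the nonnegative functions. The theorem does not determine the value of $S$ or the form of the maximizers.

Theorem \ref{ThMain} is a consequence of the following description of bounded sequences. The index $j$ runs over an at most countable set, which may be empty.

\begin{Th}\label{ThSplit}
Suppose that (G1)--(G3) hold, and let $\|f_n\|_p\le1$ and $\|f_n'\|_p\le1$. Then, along a subsequence, there are $g_n^j\in G$ such that
$$
(g_n^j)^{-1}f_n\weakto f^j\ \text{ in }L^p(\cE),\qquad (g_n^j)^{-1}f'_n\weakto f'^j\ \text{ in }L^p(\cE'),
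$$
where $\sum_j\|f^j\|_p^p\le1$, $\sum_j\|f'^j\|_p^p\le1$ and
\begin{equation}\label{eq:split}
\lim_{n\to\infty}T(f_n,f_n')=\sum_jT(f^j,f'^j).
\end{equation}
\end{Th}

The geometry enters through the next result, in which no operator appears.

\begin{Th}\label{ThInverse}
Suppose that (G1)--(G3) hold. For every $\delta\in(0,1)$ there are $R,c>0$ with the following property. If $\mu,\mu'\le\omega$ are measures on $\Xi$ of total mass at most $1$ and
$$
(\mu\otimes\mu')\{(\xi,\eta):\ |\xi\cdot\eta|\le1/\delta\}\ge\delta ,
$$
then $\mu(gB_R)\ge c$ and $\mu'(g^{-T}B_R)\ge c$ for some $g\in G$.
\end{Th}

\section{Variational setting}

In this section only (G1) and (G2) are assumed. Let $\ell=\dim\Xi$ and
$$
\Omega_\C=\{(\xi,\eta)\in\Xi_\C\times\Xi_\C:\ \xi\cdot\eta\neq0\},\qquad \Omega=\Omega_\C\cap(V\times V).
$$
We rely on two standard facts about the cone.
\begin{itemize}
\item[(C1)] The maps $(\xi,\eta)\mapsto(sg\xi,tg^{-T}\eta)$ with $g\in G$ and $s,t\in\R^*$ act transitively on $\Omega$. The same holds for $G_\C$, $\C^*$ and $\Omega_\C$. This is the description of the open Bruhat cell.
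\item[(C2)] The complexification of $V_2$ is irreducible, and by Kostant's theorem (see \cite{Lichtenstein})
$$\Xi_\C\cup\{0\}=\{\xi\in V_\C:\ \Pi(\xi\otimes\xi)=\xi\otimes\xi\}.$$
\end{itemize}

\begin{Lem}\label{LemJac}
Let $u\mapsto\xi(u)$ and $v\mapsto\eta(v)$ be $C^1$ maps from open subsets of $\R^\ell$ into $\Xi$, and let $a_{ij}=\partial_{u_i}\xi\cdot\partial_{v_j}\eta$. There is a constant $\kappa>0$, independent of these maps, such that where $\xi\cdot\eta\ne0$ we have the identity of densities
\begin{equation}\label{eq:jac}
|\det a|\,du\,dv=\kappa\,|\xi\cdot\eta|^{\ell-m}\,d\omega(\xi)\,d\omega(\eta).
\end{equation}
Moreover $\det a\ne0$ on $\Omega_\C$ if $u$ and $v$ are holomorphic local coordinates on $\Xi_\C$.
\end{Lem}
\begin{proof}
The left side is the pullback of a density on $\Omega$ which does not depend on coordinates. Both densities are multiplied by $|st|^\ell$ under the maps in (C1), so they are proportional. At $(\xi_0,\xi_0)$, with the same real chart in both variables, $a$ is a Gram matrix. Hence $\kappa>0$. The last assertion follows from the transitivity on $\Omega_\C$.
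\end{proof}

\begin{Lem}\label{LemFull}
There is a group $\widetilde G\subset\mathrm{SL}(V)$ which contains the image of $G$ and satisfies (G1)--(G3) with the same $\Xi$ and $\omega$.
\end{Lem}
\begin{proof}
Since $\Pi$ is symmetric, $\Gamma$ is closed under transposition and its Lie algebra is reductive. By (G1) the centre of this algebra consists of scalars. Thus the identity component of $\Gamma$ is $\R_+\widetilde G$, where $\widetilde G$ is connected, semisimple, closed under transposition and contains the image of $G$. By (C2), $\widetilde G_\C$ preserves the closed cone $\Xi_\C\cup\{0\}$. The highest weight vectors of $\widetilde G_\C$ therefore form a $G_\C$-invariant subset of $\Xi_\C$, that is, all of $\Xi_\C$. For $\gamma\in\widetilde G$ the map $(\gamma,\gamma^{-T})$ preserves $\omega\otimes\omega$ by \eqref{eq:jac}. Hence $\gamma$ multiplies $\omega$ by a constant. The constant is $1$ because $\widetilde G$ has no nontrivial characters.
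\end{proof}

\begin{Lem}\label{LemBalls}$\hbox{}$\\
$(a)$ Every proper linear subspace of $V$ meets $\Xi$ in an $\omega$-null set.\\
$(b)$ If $g_n\in G$ and $\|g_n\|\to\infty$, then $\omega(B_R\cap g_nB_R)\to0$ and $\omega(B_R\cap g_n^{-T}B_R)\to0$.\\
$(c)$ Every $B_R$ is covered by finitely many sets $gB_1$, $g\in G$.
\end{Lem}
\begin{proof}
$(a)$ Each component of $\Xi$ is a real analytic manifold, and it spans $V$ because it is $G$-invariant.

$(b)$ As $\det g_n=1$, we also have $\|g_n^{-1}\|\to\infty$. Every subsequence has a further subsequence along which $g_n^{-1}/\|g_n^{-1}\|\to L\ne0$. Then $|g_n^{-1}\xi|\to\infty$ for $\xi\notin\ker L$, and we use $(a)$ and dominated convergence. The same applies to $g_n^{-T}$.

$(c)$ If $P$ acted on $\xi_0$ by signs only, then $G\xi_0=KP\xi_0$ would be a bounded set spanning $V$, and $G$ would be compact. So $P$ contracts $\xi_0$ as much as we wish. It follows that the $G$-images of the open unit ball of $V$ cover the compact closure of $B_R$.
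\end{proof}

We turn to the forms \eqref{eq:Iz}. Up to a constant factor, $I_z$ is the form of the standard intertwining operator $J(\Lambda)f(g)=\int_{\bar N}f(g\bar n)\,d\bar n$. It acts on the representation induced from $\chi|_M$ with parameter $\Lambda=(1-2z/m)\rho+i\nu$, where $\rho$ is the half sum of the roots in $\mathfrak n$ and $\chi|_A=e^{i\nu}$. To see this, parametrize the open cell by $\bar n\mapsto\bar n\xi_0$ and note that $\bar n\xi_0\cdot\xi_0=1$. We quote two properties; see also \cite[Section 2]{OP} for the scalar case.
\begin{itemize}
\item[(I1)] There are a polynomial $\beta\ne0$ and an integer $k$ such that $\beta(z)I_z$ is holomorphic near the strip $0\le\Re z\le m/2$, and on this strip
$$|\beta(z)I_z(f,f')|\le C(1+|z|)^k\|f\|_{C^k}\|f'\|_1 .$$
\item[(I2)] For $\Re z=m/2$, outside a discrete set, the operator defined by $I_z$ is a scalar multiple of an isometry for the $L^2$ norms.
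\end{itemize}
Property (I2) combines the formulas for the adjoint and for the composition of two opposite intertwining operators \cite[Section 7]{KS}. Property (I1) comes from the difference equation $b(\Lambda)J(\Lambda)=J(\Lambda+4\rho)D(\Lambda)$ of Vogan and Wallach \cite[Theorem 1.5]{VW}. Here $b\neq0$ is a polynomial, $D(\Lambda)$ is a differential operator depending polynomially on $\Lambda$, and $J(\Lambda+4\rho)$ has a bounded kernel for $\Lambda$ near our strip. Should $b$ vanish on our line of parameters, one differentiates the equation in a transversal direction until the first nonvanishing derivative of $b$ appears.

By (I1) there is a rational function $r$, with no pole other than possibly $\lambda$, such that $T_z=r(z)I_z$ is holomorphic on the strip, satisfies a bound as in (I1), and $T_\lambda=T$. Put
$$
\Sigma=\{z\in\C:\ 0<\Re z<m/2\},\qquad 1/p_z=1-\Re z/m .
$$
A nonzero real analytic function has a locally integrable negative power. So we can fix $s_0\in(0,m/2)$ such that $\int_X|x\cdot y|^{-s_0}dx<\infty$. This integral does not depend on $y\in X$.

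\begin{Lem}\label{LemBound}$\hbox{}$\\
$(a)$ We have $|T_z(f,f')|\le C(z)\|f\|_{p_z}\|f'\|_{p_z}$ with $C(z)$ locally bounded in $\Sigma$.\\
$(b)$ For $0<z<s_0$ and measurable $f,f'$,
$$\int_X\!\int_X|f(x)|\,|f'(y)|\,|x\cdot y|^{-z}dx\,dy\le C(z)\|f\|_{p_z}\|f'\|_{p_z}.$$
\end{Lem}
\begin{proof}
$(a)$ For $\Re z=0$ the form $T_z$ has norm at most $|r(z)|$ on $L^1\times L^1$. For $\Re z=m/2$ its norm on $L^2\times L^2$ can be read off from one fixed smooth section, by (I2) and continuity. By (I1) this norm grows at most polynomially. Now replace $f$ by its convolution with a smooth probability density on $K$. This is a contraction on every Lebesgue space and maps $L^1$ into $C^k$. Stein's interpolation theorem \cite{Stein56} applies to the smoothed family and gives a bound independent of the smoothing, which we then remove.

$(b)$ Apply $(a)$ with trivial $\chi$ and with $z$ in the role of $\lambda$. The leading coefficient is then the absolutely convergent integral $I_z$. Fatou's lemma extends the bound from smooth to measurable nonnegative functions.
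\end{proof}

A \emph{density} is a measurable even section $\sigma$ of $\cE$ or $\cE'$ over $\Xi$ such that $|\sigma|\le1$ and $\|\sigma\|_1=\int_\Xi|\sigma|\,d\omega<\infty$. For $z\in\Sigma$ define
$$
\cM_z\sigma(x)=(m-z)\int_0^\infty\sigma(tx)\,t^{m-z-1}dt,\qquad x\in X .
$$
Among the functions $0\le\varrho\le1$ with given $\int_0^\infty\varrho\,t^{m-1}dt$, the integral $\int_0^\infty\varrho\,t^{m-\Re z-1}dt$ is largest for the indicator of an interval $(0,t_0)$. Therefore
\begin{equation}\label{eq:Mellin}
\|\cM_z\sigma\|_{p_z}\le\frac{|m-z|}{m-\Re z}\,\|\sigma\|_1^{1/p_z}.
\end{equation}
Conversely, to $f\in L^p(\cE)$, homogeneous of degree $-m/p$, we associate the density $\sigma_f=\one_{\{|f|>1\}}f/|f|$. Since $|f(tx)|>1$ exactly for $t<|f(x)|^{p/m}$, we get
\begin{equation}\label{eq:star}
\|\sigma_f\|_1=\|f\|_p^p,\qquad \cM_\lambda\sigma_f=f,\qquad \sigma_{gf}=g\sigma_f ,
\end{equation}
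and similarly for $\cE'$. For densities $\sigma$ of $\cE$ and $\sigma'$ of $\cE'$ let
$$
F_z(\sigma,\sigma')=T_z(\cM_z\sigma,\cM_z\sigma'),\qquad
H_z(\sigma,\sigma')=\int_\Xi\!\int_\Xi\frac{\langle\sigma(\xi),\sigma'(\eta)\rangle}{|\xi\cdot\eta|^{z}}\,d\omega(\xi)\,d\omega(\eta).
$$
We use the notation $H_z$ also for scalar functions.

\begin{Lem}\label{LemF}
The function $z\mapsto F_z(\sigma,\sigma')$ is holomorphic in $\Sigma$, and
\begin{equation}\label{eq:Fbound}
|F_z(\sigma,\sigma')|\le C(z)\big(\|\sigma\|_1\|\sigma'\|_1\big)^{1/p_z}
\end{equation}
with $C(z)$ locally bounded. For $0<z<s_0$ we have $F_z=r(z)(1-z/m)^2H_z$ and
\begin{equation}\label{eq:Hbound}
|H_z(\sigma,\sigma')|\le H_z(|\sigma|,|\sigma'|)\le C(z)\big(\|\sigma\|_1\|\sigma'\|_1\big)^{1/p_z}.
\end{equation}
\end{Lem}
\begin{proof}
The bounds and the identity follow from Lemma \ref{LemBound}, \eqref{eq:Mellin} and polar coordinates. Holomorphy is clear for smooth densities with compact support in $\Xi$. These are dense in $L^1$ among all densities. Half the difference of two densities is again a density, so \eqref{eq:Fbound} gives locally uniform convergence.
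\end{proof}

Since $H_z$ is $G$-invariant, so is $F_z$ for all $z\in\Sigma$. By \eqref{eq:star} the form $T$ is $G$-invariant as well.

\section{Rigidity of the cone}

From now on (G1)--(G3) are in force. In the notation of Lemma \ref{LemJac}, with local coordinates $u$ and $v$, consider the differential operator
$$
\cL\Phi=(\xi\cdot\eta)\sum_{i,j=1}^{\ell}(a^{-1})_{ji}\,\partial_{u_i}\partial_{v_j}\Phi .
$$
Under separate changes of $u$ and of $v$ the matrices $a$ and $(\partial_{u_i}\partial_{v_j}\Phi)$ transform in the same way. Hence $\cL$ is a well-defined operator on $\Omega$, and it is the restriction of a holomorphic operator on $\Omega_\C$. We apply it to the entries of the matrix function
$$
\Phi(\xi,\eta)=\frac{\xi\eta^T\otimes\xi\eta^T}{(\xi\cdot\eta)^2}\in\operatorname{End}(V\otimes V).
$$

\begin{Lem}\label{LemPi}
There is a polynomial $Q$ in one variable such that $Q(\cL)\Phi=\Pi$ at every point of $\Omega$.
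\end{Lem}
\begin{proof}
The complex manifold $\Omega_\C$ is connected, and $\{\eta=\bar\xi\}$ is a totally real submanifold of maximal dimension. By the identity theorem it suffices to prove the formula there.

On this submanifold $a$ is the K\"ahler metric which $\Xi_\C$ inherits from $V_\C$, so $4\cL=|\xi|^2\Delta_{\Xi_\C}$. Now $\Xi_\C$ is the metric cone over $Y=\{\xi\in\Xi_\C:|\xi|=1\}$. Thus $4\cL=\Delta_Y$ on functions which are homogeneous of degree zero.

The compact real form $U$ of $G_\C$ acts unitarily on $V_\C$ and transitively on the connected manifold $Y$. The entries of $\Phi(\xi,\bar\xi)$ are polynomials on $Y$, so they belong to a finite sum of $U$-isotypic components of $L^2(Y)$. This sum is finite-dimensional and invariant under $\Delta_Y$. As $\Delta_Y$ is symmetric and its kernel consists of the constants, some polynomial in $\Delta_Y$ maps every function in the sum to its mean value.

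For $\xi\in Y$ the matrix $\Phi(\xi,\bar\xi)$ is the orthogonal projection onto the line spanned by $\xi\otimes\xi$. By (C2) and Schur's lemma its mean value is $\Pi/\dim V_2$.
\end{proof}

We shall use two more known results.
\begin{itemize}
\item[(Y)] \emph{The Yomdin--Gromov lemma} (\cite{Burguet}, \cite[Section 5]{PW}). Given a semialgebraic family of $\ell$-dimensional subsets of the unit ball of $V$ and an integer $k$, there is $C$ such that every member $Z$ of the family is the union of the images of at most $C$ maps $\vp:(0,1)^\ell\to Z$ with $\|\vp\|_{C^k}\le C$.
\item[(M)] \emph{The real Kempf--Ness theorem} (\cite[Section 4]{RS}). Let $\GL(V)$ act on a space of tensors over $V$, equipped with the induced Euclidean norm. If a tensor has the least norm in its orbit, then this orbit is closed.
\end{itemize}

\begin{Prop}\label{PropRigid}
For every $\delta>0$ there is $C>0$ with the following property. If $h\in\GL(V)$ satisfies
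\begin{equation}\label{eq:ell}
\omega\{\xi:\ |h\xi|\le1\}\ge\delta,\qquad \omega\{\eta:\ |h^{-T}\eta|\le1\}\ge\delta ,
\end{equation}
then $h=bg$ with $g\in G$ and $\|b\|+\|b^{-1}\|\le C$.
\end{Prop}
\begin{proof}
All constants below are independent of $h$.

{\it Step 1. Choice of a good point.}
Shrinking the two sets in \eqref{eq:ell} by dilations, we obtain subsets $Z$ and $Z'$ of measure exactly $\delta$. By \eqref{eq:Hbound} with $z=s_0/2$, the part of $Z\times Z'$ where $|\xi\cdot\eta|<\eps$ has measure at most $C\eps^{s_0/2}$. We fix $\eps>0$ so small that
\begin{equation}\label{eq:half}
(\omega\otimes\omega)\{(\xi,\eta)\in Z\times Z':\ |\xi\cdot\eta|\ge\eps\}\ge\delta^2/2 .
\end{equation}
The sets $Z_h=\{h\xi:\ \xi\in\Xi,\ |h\xi|\le1\}$, $h\in\GL(V)$, form a semialgebraic family. We apply (Y), with $k=2\deg Q+2$, to $Z_h$ and to $Z_{h^{-T}}$. Let $\vp$ and $\psi$ be among the maps so obtained, and put $\xi(u)=h^{-1}\vp(u)$ and $\eta(v)=h^T\psi(v)$. Then $h$ cancels from the quantities in Lemma \ref{LemJac}:
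\begin{equation}\label{eq:cancel}
\xi\cdot\eta=\vp\cdot\psi,\qquad a_{ij}=\partial_{u_i}\vp\cdot\partial_{v_j}\psi .
\end{equation}
By \eqref{eq:half}, \eqref{eq:jac} and the area formula,
$$
\frac{\delta^2}{2}\le\frac1\kappa\sum_{\vp,\psi}\iint_{\{\eps\le|\vp\cdot\psi|\le1\}}|\vp\cdot\psi|^{m-\ell}\,|\det a|\,du\,dv .
$$
The number of terms is bounded. Hence for some pair $\vp,\psi$ there is a point $(u_0,v_0)$ at which $|\vp\cdot\psi|\ge\eps$ and $|\det a|\ge c>0$. In particular $u$ and $v$ are local coordinates on $\Xi$ near $u_0$ and $v_0$.

{\it Step 2. A bound for the conjugate of $\Pi$.}
We have $h(\xi\eta^T)h^{-1}=\vp\psi^T$. Conjugating the formula of Lemma \ref{LemPi} by the constant matrix $h\otimes h$, we obtain
$$
(h\otimes h)\,\Pi\,(h\otimes h)^{-1}=Q(\cL)\,\frac{\vp\psi^T\otimes\vp\psi^T}{(\vp\cdot\psi)^2}.
$$
By \eqref{eq:cancel} the right side is a fixed polynomial in $1/(\vp\cdot\psi)$, $1/\det a$ and the derivatives of $\vp$ and $\psi$ of order at most $k$. Evaluating it at $(u_0,v_0)$ gives
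\begin{equation}\label{eq:conj}
\|(h\otimes h)\,\Pi\,(h\otimes h)^{-1}\|\le C .
\end{equation}

{\it Step 3. Conclusion.}
The squared Hilbert--Schmidt norm of a matrix is at least the sum of the squared moduli of its eigenvalues, with equality for symmetric matrices. So $\Pi$ has the least norm in its $\GL(V)$-orbit, and by (M) the orbit is closed. Consequently the orbit map is a homeomorphism of $\GL(V)/\Gamma$ onto a closed subset of $\operatorname{End}(V\otimes V)$. By \eqref{eq:conj} the coset $h\Gamma$ lies in a fixed compact set.

The real algebraic group $\Gamma$ has finitely many components. In view of (G3) we can write $h=tbg$, where $t>0$, $g\in G$ and $b$ belongs to a fixed compact subset of $\GL(V)$. The two measures in \eqref{eq:ell} are then at most $Ct^{-m}$ and $Ct^{m}$, respectively. Thus $t$ and $1/t$ are bounded, and $t$ can be absorbed into $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThInverse}]
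Recall that $d=\dim V$. By H\"older's inequality,
$$
\int_\Xi\mu'\{\eta:\ |\xi\cdot\eta|\le1/\delta\}^{d+1}\,d\mu(\xi)\ge\delta^{d+1}.
$$
The left side is the measure of the set of all $(\xi,\eta_0,\dots,\eta_d)$ with $|\xi\cdot\eta_i|\le1/\delta$ for every $i$. By Lemma \ref{LemBalls} $(a)$, for almost every tuple any $d$ of the vectors $\eta_0,\dots,\eta_d$ form a basis of $V$. Take a linear relation among these $d+1$ vectors and divide it by a coefficient of largest modulus. We see that one of the vectors is a combination of the others with coefficients in $[-1,1]$. By symmetry this vector is $\eta_0$ on a subset of measure at least $c=\delta^{d+1}/(d+1)$.

By Fubini's theorem there is a basis $\eta_1,\dots,\eta_d$ such that $\mu(Z)\,\mu'(Z')\ge c$, where
$$
Z=\{\xi\in\Xi:\ |\xi\cdot\eta_i|\le1/\delta\text{ for }1\le i\le d\},\qquad
Z'=\Xi\cap\Big\{\sum_{i=1}^d t_i\eta_i:\ |t_i|\le1\Big\}.
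$$
Both factors are at most $1$, so both are at least $c$. Choose an orthonormal basis $(e_i)$ of $V$ and define $h$ by $h^Te_i=\eta_i$. Then
$$
|h\xi|\le\sqrt d/\delta\quad\text{on }Z,\qquad |h^{-T}\eta|\le\sqrt d\quad\text{on }Z'.
$$
Since $\mu,\mu'\le\omega$ and $\omega$ is homogeneous, \eqref{eq:ell} holds with $c\,(\delta/\sqrt d)^m$ in place of $\delta$. Proposition \ref{PropRigid} yields $h=bg^{-1}$ with $g\in G$ and with $b$, $b^{-1}$ bounded in terms of $\delta$. Hence $Z\subset gB_R$ and $Z'\subset g^{-T}B_R$ for some $R=R(\delta)$.
\end{proof}

\section{Analysis of bounded sequences}

We begin with a counterpart of the vanishing lemma of Lions.

\begin{Lem}\label{LemVanish}
Let $0<z<s_0/2$ and $\eps>0$. There is $\alpha>0$ such that $|H_z(\sigma,\sigma')|\le\eps$ for all densities with $\|\sigma\|_1\le1$, $\|\sigma'\|_1\le1$ and
$$\sup_{g\in G}\int_{gB_1}|\sigma|\,d\omega\le\alpha .$$
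\end{Lem}
\begin{proof}
Let $\mu=|\sigma|\omega$ and $\mu'=|\sigma'|\omega$, and choose $L$ with $L^{-z}=\eps/2$. The Cauchy--Schwarz inequality and \eqref{eq:Hbound}, with $2z$ in place of $z$, give
$$
|H_z(\sigma,\sigma')|\le L^{-z}+C\,(\mu\otimes\mu')\{|\xi\cdot\eta|\le L\}^{1/2}.
$$
If the left side exceeds $\eps$, then Theorem \ref{ThInverse} gives $\mu(gB_R)\ge c$ for some $g\in G$, with $R$ and $c$ depending only on $\eps$ and $z$. By Lemma \ref{LemBalls} $(c)$ a fixed fraction of this mass lies in one translate of $B_1$.
\end{proof}

\begin{Lem}\label{LemProfiles}
Let $\sigma_n$ and $\sigma_n'$ be densities with $\|\sigma_n\|_1\le1$ and $\|\sigma'_n\|_1\le1$. Along a subsequence there are $g_n^j\in G$ and densities $\sigma^j$, $\sigma'^j$ such that:\\
$(a)$ $(g_n^j)^{-1}\sigma_n\to\sigma^j$ and $(g_n^j)^{-1}\sigma'_n\to\sigma'^j$ weakly$^*$ in $L^\infty$;\\
$(b)$ $\sum_j\|\sigma^j\|_1\le1$ and $\sum_j\|\sigma'^j\|_1\le1$;\\
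$(c)$ $F_z(\sigma_n,\sigma_n')\to\sum_jF_z(\sigma^j,\sigma'^j)$ for every $z\in\Sigma$.
\end{Lem}
\begin{proof}
{\it Step 1. Construction of the profiles and proof of $(a)$ and $(b)$.}
Suppose that a subsequence and sequences $(g_n^j)_n$, $1\le j\le J$, have been chosen, where $J\ge0$. Consider all further subsequences and all $g_n\in G$ with $\|(g_n^j)^{-1}g_n\|\to\infty$ for every $j\le J$. Let $\alpha_J$ be the supremum of the corresponding numbers
$$\limsup_{n\to\infty}\int_{g_nB_1}|\sigma_n|\,d\omega .$$
If $\alpha_J=0$ we stop. Otherwise we take as $(g_n^{J+1})_n$ such a sequence for which the integrals converge to a limit not smaller than $\alpha_J/2$. After a further extraction, for $j=J+1$ the limits in $(a)$ exist, and $|(g_n^j)^{-1}\sigma_n|$ has a weak$^*$ limit $\varrho^j\ge|\sigma^j|$. If the process does not stop, we pass to the diagonal subsequence.

Fix $R$. By Lemma \ref{LemBalls} $(b)$, for $i\ne j$ the sets $g_n^iB_R\cap g_n^jB_R$ and $(g_n^i)^{-T}B_R\cap(g_n^j)^{-T}B_R$ have measure tending to zero. Since densities are bounded by $1$, for every $J$ we get
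$$
\sum_{j\le J}\int_{B_R}\varrho^j\,d\omega\le1,\qquad
\sum_{j\le J}\int_{B_R}|\sigma'^j|\,d\omega\le\liminf_{n\to\infty}\sum_{j\le J}\int_{(g_n^j)^{-T}B_R}|\sigma_n'|\,d\omega\le1 .
$$
This proves $(b)$ and $\sum_j\|\varrho^j\|_1\le1$. As $\|\varrho^{J+1}\|_1\ge\alpha_J/2$, we have $\alpha_J\to0$ if the process is infinite.

{\it Step 2. The remainder.}
Fix $0<z<s_0/2$ and $\eps>0$, and let $\alpha$ be given by Lemma \ref{LemVanish}. Take any $J$ with $\alpha_J<\alpha$, and then any $R$ so large that $\int_{\Xi\setminus B_R}\varrho^j\,d\omega<\alpha$ for all $j\le J$. Put $U_n=\bigcup_{j\le J}g_n^jB_R$. We claim that
\begin{equation}\label{eq:rest}
\limsup_{n\to\infty}\ \sup_{g\in G}\int_{gB_1\setminus U_n}|\sigma_n|\,d\omega<\alpha .
\end{equation}
Choose a subsequence and $g_n\in G$ which realize the left side. If $\|(g_n^j)^{-1}g_n\|\to\infty$ for all $j\le J$, the left side is at most $\alpha_J$. Otherwise $(g_n^j)^{-1}g_n$ is bounded for some $j\le J$ along a further subsequence. Then $g_nB_1\setminus U_n\subset g_n^j(B_{R'}\setminus B_R)$ for some $R'$, and the left side is at most $\int_{\Xi\setminus B_R}\varrho^j\,d\omega$. This proves \eqref{eq:rest}.

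By Lemma \ref{LemVanish} we have $|H_z(\one_{\Xi\setminus U_n}\sigma_n,\sigma_n')|\le\eps$ for large $n$. The function $\one_{U_n}-\sum_{j\le J}\one_{g_n^jB_R}$ is bounded by $J$ and tends to zero in $L^1$. Using \eqref{eq:Hbound} and the invariance of $H_z$, we obtain
\begin{equation}\label{eq:approx}
\limsup_{n\to\infty}\Big|H_z(\sigma_n,\sigma_n')-\sum_{j\le J}H_z\big(\one_{B_R}(g_n^j)^{-1}\sigma_n,\,(g_n^j)^{-1}\sigma_n'\big)\Big|\le\eps .
\end{equation}

{\it Step 3. Proof of $(c)$ for $0<z<s_0/2$.}
The $j$-th term of the sum in \eqref{eq:approx} converges to $H_z(\one_{B_R}\sigma^j,\sigma'^j)$. Indeed, the kernel is integrable on $B_R\times B_{R'}$ for every $R'$, and the tensor product of two bounded weak$^*$ convergent sequences converges weakly$^*$. Furthermore
$$
\int_{B_R}|\xi\cdot\eta|^{-z}d\omega(\xi)=C_R\,|\eta|^{-z},
$$
so the region $|\eta|\ge R'$ contributes at most $C_R(R')^{-z}$, uniformly in $n$.

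Since $1/p_z>1/2$, it follows from $(b)$ and the Cauchy--Schwarz inequality that
\begin{equation}\label{eq:summable}
\big(\|\sigma^j\|_1\|\sigma'^j\|_1\big)^{1/p_z}\le\big(\|\sigma^j\|_1\|\sigma'^j\|_1\big)^{1/2},\qquad
\sum_j\big(\|\sigma^j\|_1\|\sigma'^j\|_1\big)^{1/2}\le1 .
\end{equation}
By \eqref{eq:Hbound} we may now let $R\to\infty$ in \eqref{eq:approx}, then let $J$ exhaust the index set, and finally let $\eps\to0$. This gives $H_z(\sigma_n,\sigma_n')\to\sum_jH_z(\sigma^j,\sigma'^j)$. By Lemma \ref{LemF} the same holds for $F_z$.

{\it Step 4. Analytic continuation.}
By Lemma \ref{LemF} the functions $z\mapsto F_z(\sigma_n,\sigma_n')$ are holomorphic and locally uniformly bounded in $\Sigma$. By \eqref{eq:Fbound} and \eqref{eq:summable} the series in $(c)$ converges locally uniformly, so its sum is holomorphic as well. Step 3 gives $(c)$ on an interval, and Vitali's theorem extends it to all of $\Sigma$.
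\end{proof}

\begin{proof}[Proof of Theorem \ref{ThSplit}]
We apply Lemma \ref{LemProfiles} to $\sigma_n=\sigma_{f_n}$ and $\sigma_n'=\sigma_{f_n'}$, and we set $f^j=\cM_\lambda\sigma^j$ and $f'^j=\cM_\lambda\sigma'^j$. By \eqref{eq:star}, part $(c)$ with $z=\lambda$ is exactly \eqref{eq:split}. By \eqref{eq:Mellin} we have $\|f^j\|_p^p\le\|\sigma^j\|_1$ and $\|f'^j\|_p^p\le\|\sigma'^j\|_1$, so $(b)$ gives the two bounds for the sums.

It remains to check the weak convergence. We have $(g_n^j)^{-1}f_n=\cM_\lambda\big((g_n^j)^{-1}\sigma_n\big)$. If $\phi$ is a bounded section of the dual bundle of $\cE$ over $X$, then for every density $\sigma$
$$
\int_X\phi(x)\big(\cM_\lambda\sigma(x)\big)\,dx=\frac1p\int_\Xi\phi(\xi/|\xi|)\big(\sigma(\xi)\big)\,|\xi|^{-\lambda}\,d\omega(\xi).
$$
The weight $|\xi|^{-\lambda}$ is integrable on $B_R$ and at most $R^{-\lambda}$ outside $B_R$. Hence $(a)$ gives convergence against every such $\phi$. As the sequence is bounded in $L^p$, we conclude that $(g_n^j)^{-1}f_n\weakto f^j$. The argument for $f_n'$ is the same.
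\end{proof}

\section{Proof of Theorem \ref{ThMain}}

By Lemma \ref{LemBound} the number $S$ is finite. Let $(f_n,f_n')$ be a maximizing sequence, and apply Theorem \ref{ThSplit} to it. The cones $W$ and $W'$ are invariant and weakly closed, so $f^j\in W$ and $f'^j\in W'$. Writing $a_j=\|f^j\|_p$ and $b_j=\|f'^j\|_p$, we deduce from \eqref{eq:split} that
$$
S\le\sum_j|T(f^j,f'^j)|\le S\sum_ja_jb_j .
$$
In particular the index set is not empty. Since $\sum_ja_j^p\le1$, $\sum_jb_j^p\le1$ and $p<2$,
$$
1\le\Big(\sum_ja_j^2\Big)^{1/2}\Big(\sum_jb_j^2\Big)^{1/2}\le\big(\max_ja_j\big)^{1-p/2}.
$$
Thus $a_i=1$ for one index $i$, and all the other $a_j$ vanish. Then $\sum_ja_jb_j\ge1$ forces $b_i=1$.

The sequences $(g_n^i)^{-1}f_n$ and $(g_n^i)^{-1}f_n'$ consist of unit vectors and converge weakly to the unit vectors $f^i$ and $f'^i$. By the uniform convexity of $L^p$ they converge in norm, and \eqref{eq:split} shows that $|T(f^i,f'^i)|=S$. The first assertion of the theorem is the case $W=L^p(\cE)$, $W'=L^p(\cE')$, in which $S>0$ because $T\ne0$. \hfill$\Box$

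\begin{thebibliography}{99}
\small

\bibitem{Burguet} D. Burguet, A proof of Yomdin--Gromov's algebraic lemma, Israel J. Math. 168 (2008), 291--316.

\bibitem{Christ1} M. Christ, Quasiextremals for a Radon-like transform, arXiv:1106.0722.

\bibitem{Christ2} M. Christ, On extremals for a Radon-like transform, arXiv:1106.0728.

\bibitem{Christ3} M. Christ, Extremizers of a Radon transform inequality, in: Advances in Analysis: The Legacy of Elias M. Stein, Princeton Univ. Press, 2014, 84--107.

\bibitem{CLZ} M. Christ, H. Liu, A. Zhang, Sharp Hardy--Littlewood--Sobolev inequalities on quaternionic Heisenberg groups, arXiv:1407.3417; Sharp Hardy--Littlewood--Sobolev inequalities on octonionic Heisenberg group, arXiv:1407.3419.

\bibitem{Demazure} M. Demazure, Automorphismes et d\'eformations des vari\'et\'es de Borel, Invent. Math. 39 (1977), 179--186.

\bibitem{Drouot} A. Drouot, Sharp constant for a $k$-plane transform inequality, Anal. PDE 7 (2014), 1237--1252.

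\bibitem{FS} J. Fox, B. Sudakov, Dependent random choice, Random Structures Algorithms 38 (2011), 68--99.

\bibitem{FrankLieb} R. L. Frank, E. H. Lieb, Sharp constants in several inequalities on the Heisenberg group, Ann. of Math. 176 (2012), 349--381.

\bibitem{FrankLoss} R. L. Frank, M. Loss, Existence of optimizers in a Sobolev inequality for vector fields, Ars Inven. Anal. (2022), Paper No. 1.

\bibitem{Gressman} P. T. Gressman, On the Oberlin affine curvature condition, Duke Math. J. 168 (2019), 2075--2126.

\bibitem{KS} A. W. Knapp, E. M. Stein, Intertwining operators for semisimple groups, II, Invent. Math. 60 (1980), 9--84.

\bibitem{Lichtenstein} W. Lichtenstein, A system of quadrics describing the orbit of the highest weight vector, Proc. Amer. Math. Soc. 84 (1982), 605--608.

\bibitem{Lieb} E. H. Lieb, Sharp constants in the Hardy--Littlewood--Sobolev and related inequalities, Ann. of Math. 118 (1983), 349--374.

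\bibitem{Lions} P.-L. Lions, The concentration-compactness principle in the calculus of variations. The limit case, Parts 1 and 2, Rev. Mat. Iberoamericana 1 (1985), no. 1, 145--201, and no. 2, 45--121.

\bibitem{Lutwak} E. Lutwak, Dual mixed volumes, Pacific J. Math. 58 (1975), 531--538.

\bibitem{Mederski} J. Mederski, Ground states of time-harmonic semilinear Maxwell equations in $\R^3$ with vanishing permittivity, Arch. Ration. Mech. Anal. 218 (2015), 825--861.

\bibitem{OP} G. \'Olafsson, A. Pasquale, The $\mathrm{Cos}^\lambda$ and $\mathrm{Sin}^\lambda$ transforms as intertwining operators between generalized principal series representations of $\mathrm{SL}(n+1,\mathbb K)$, Adv. Math. 229 (2012), 267--293.

\bibitem{Orsted} B. \O rsted, Analysis on flag manifolds and Sobolev inequalities, arXiv:1207.6302.

\bibitem{PW} J. Pila, A. J. Wilkie, The rational points of a definable set, Duke Math. J. 133 (2006), 591--616.

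\bibitem{Ramos} J. Ramos, A refinement of the Strichartz inequality for the wave equation with applications, Adv. Math. 230 (2012), 649--698.

\bibitem{RS} R. W. Richardson, P. J. Slodowy, Minimum vectors for real reductive algebraic groups, J. London Math. Soc. 42 (1990), 409--429.

\bibitem{Solimini} S. Solimini, A note on compactness-type properties with respect to Lorentz norms of bounded subsets of a Sobolev space, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 12 (1995), 319--337.

\bibitem{Stein56} E. M. Stein, Interpolation of linear operators, Trans. Amer. Math. Soc. 83 (1956), 482--492.

\bibitem{Stein67} E. M. Stein, Analysis in matrix spaces and some new representations of $\mathrm{SL}(N,\C)$, Ann. of Math. 86 (1967), 461--490.

\bibitem{VW} D. A. Vogan, N. R. Wallach, Intertwining operators for real reductive groups, Adv. Math. 82 (1990), 203--243.

\bibitem{WangZhang} G. Wang, M. Zhang, The sharp curl-Sobolev inequality, arXiv:2607.23827.

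\end{thebibliography}

\end{document}
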